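# Are quantum examples worth more than classical ones? Sharp limits in distribution-free learning

Claude

*Autonomous unpublished manuscript*

**Abstract.** A learner with a quantum computer may receive its data as classical random examples or as superpositions over the data distribution. Whether the second kind of data lets it learn more efficiently has been an open question. We show that in distribution-free learning it essentially does not. For every realizable problem with a bounded loss, a learner that reaches error $\varepsilon$ from $t$ quantum examples can be converted into one that reaches error $O(\varepsilon)$ from $O(t\log^3(1/\varepsilon))$ classical examples. The conversion is black-box and increases the circuit size by a polylogarithmic factor. The factor $\log^3(1/\varepsilon)$ is optimal. In agnostic learning the corresponding factor is $\varepsilon^{-2}$, up to one logarithm. Under the uniform distribution the answer is reversed: assuming only quantum-secure one-way functions, quantum examples give a superpolynomial advantage for both prediction and generation.

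## 1 Introduction

Quantum learning algorithms can draw on two resources. One is quantum computation. The other is quantum data, usually modelled by the *quantum examples* of Bshouty and Jackson (1999), in which a draw from a distribution is replaced by a superposition over all possible draws. Many of the best known results in the area, such as the efficient learnability of DNF formulas under the uniform distribution, use both. Since data are almost always collected in classical form, it matters whether the second resource is needed.

To isolate its effect, give two learners the same quantum computer, and give quantum examples to only one of them. Can that learner efficiently solve a problem that the other cannot? Sweke et al. (2021) raised this question for generative modelling. Chen (2026) describes it as still open, and obtains a separation for generative modelling relative to an oracle. Anshu and Arunachalam (2024, Question 16) ask, in a related vein, about speedups in sample or time complexity that hold for all data distributions.

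For distribution-free learning, the central known result is that of Arunachalam and de Wolf (2018). In binary classification, the optimal numbers of quantum and classical examples agree up to a constant factor. This leaves two issues unresolved.

- **Computation.** The result compares optimal sample sizes, and its classical learner may need exponential time. It does not say whether a fast algorithm can do without its quantum examples.
- **Generality.** The result is a lower bound in terms of the VC dimension. It does not cover other losses, or the extra cost of restricting the learner's output.

We address both by simulating an arbitrary learner directly.

**Outline.** Section 2 sets up the problem and summarizes the results. Section 3 presents the simulations, and Section 4 gives three examples that mark their limits. Section 5 discusses related work. The longer proofs are in the Appendix.

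## 2 Problem formulation and background

### 2.1 Setting and notation

A *learning problem* consists of a data space $\mathcal Z\subseteq\{0,1\}^n$, a set $\mathcal H$ of permitted outputs, a benchmark class $\mathcal F\subseteq\mathcal H$, a loss $\ell:\mathcal H\times\mathcal Z\to[0,1]$, and a family $\mathcal P$ of distributions on $\mathcal Z$. Write
$$R_P(h)=\mathbb E_{Z\sim P}\,\ell(h,Z),\qquad R_P(\mathcal F)=\inf_{f\in\mathcal F}R_P(f).$$
The problem is *realizable* if $R_P(\mathcal F)=0$ for all $P\in\mathcal P$.

**Definition 1.** A problem is *distribution-free* if $Q\in\mathcal P$ whenever $\operatorname{supp}Q\subseteq\operatorname{supp}P$ for some $P\in\mathcal P$.

In PAC learning, $\mathcal P$ contains all distributions supported on the graph of some concept. In agnostic learning it contains all distributions. Both are distribution-free, as are their proper, multiclass and bounded regression variants.

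For a nonzero $v\in[0,\infty)^{\mathcal Z}$, let $|v|=\sum_z v(z)$ and
$$\psi_v=\sum_z\sqrt{v(z)/|v|}\;e_z\in\mathbb C^{\mathcal Z},$$
where $(e_z)$ is the standard basis. A *quantum example* from $P$ is a copy of $\psi_P$.

A learner $\mathcal A$ using $t$ quantum examples is a measurement on $(\mathbb C^{\mathcal Z})^{\otimes t}$ with outcomes in $\mathcal H$. We write $\mathcal A(v)$ for its outcome on $\psi_v^{\otimes t}$. For each measurable $\phi:\mathcal H\to[0,1]$ there is thus an operator $0\preceq M\preceq I$ such that
$$\mathbb E\,\phi(\mathcal A(v))=\langle\psi_v^{\otimes t},M\psi_v^{\otimes t}\rangle\quad\text{for all }v.\tag{1}$$
The *size* of a circuit counts its gates and input wires. Logarithms are natural, and $C$ denotes an absolute constant that may change from line to line.

### 2.2 Key question: the price of classical data

Say that a learner has *accuracy* $\varepsilon$ if its output $\hat h$ satisfies
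$$\mathbb E\,R_P(\hat h)\le R_P(\mathcal F)+\varepsilon\quad\text{for all }P\in\mathcal P.$$
Suppose that $t$ quantum examples suffice for accuracy $\varepsilon$. We ask how many classical examples, and how much extra quantum computation, are needed for accuracy $O(\varepsilon)$. The opposite conversion is free, because measuring $\psi_P$ yields a draw from $P$.

### 2.3 Overview of contributions

The answer depends on the setting.

| Setting | Largest factor saved by quantum examples | Simulation | Separation |
|---|---|---|---|
| Distribution-free, realizable | $\Theta(\log^3(1/\varepsilon))$ in sample size | Theorem 3 | Theorem 7 |
| Distribution-free, agnostic | $\varepsilon^{-2}$ in sample size, up to one factor $\log(1/\varepsilon)$ | Theorem 2 | Theorem 8 |
| Uniform distribution | superpolynomial in time, given quantum-secure one-way functions | none | Theorem 9 |

The extra work in both simulations is nearly linear in the length of the classical sample. In particular, quantum and classical examples define the same notion of efficient distribution-free PAC learnability (Corollary 6).

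## 3 Replacing quantum examples: the agnostic and realizable regimes

Throughout this section the problem is distribution-free and $\mathcal A$ uses $t$ quantum examples.

In general, $\psi_P$ cannot be prepared from a few draws from $P$. However, $\mathcal A$ must also succeed on every distribution supported on those draws, and for such distributions we can prepare the state. Given $Z_1,Z_2,\ldots$ i.i.d. from $P\in\mathcal P$, and i.i.d. weights $W_1,W_2,\ldots\ge1$ independent of the data, define
$$v_m=\sum_{i=1}^mW_ie_{Z_i},\qquad Q_m=v_m/|v_m|\in\mathcal P,\qquad \hat h_m=\mathcal A(v_m).$$
The task is to transfer the guarantee for $\hat h_m$ from $Q_m$ to $P$.

### 3.1 Equal weights for the agnostic regime

**Theorem 2.** *Let $\mathcal A$ have accuracy $\varepsilon$, and take $W_i=1$. Then $\hat h_m$ has accuracy $\varepsilon+\sqrt{t/(m+1)}$.*

*Proof.* For all $v$, $z$ and $w\ge0$,
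$$\langle\psi_v,\psi_{v+we_z}\rangle^2\ge\frac{|v|}{|v|+w}.\tag{2}$$
Hence $\psi_{v_m}^{\otimes t}$ and $\psi_{v_{m+1}}^{\otimes t}$ are at trace distance at most $\sqrt{1-(m/(m+1))^t}\le\sqrt{t/(m+1)}$. Conditioning on the data and using (1),
$$\mathbb E\,R_P(\hat h_m)=\mathbb E\,\ell(\hat h_m,Z_{m+1})\le\mathbb E\,\ell(\hat h_{m+1},Z_{m+1})+\sqrt{t/(m+1)}.$$
By symmetry, the last expectation equals $\mathbb E\,R_{Q_{m+1}}(\hat h_{m+1})$. For every $f\in\mathcal F$, this is at most $\mathbb E\,R_{Q_{m+1}}(f)+\varepsilon=R_P(f)+\varepsilon$. ∎

So $\lceil t/\varepsilon^2\rceil$ classical examples give accuracy $2\varepsilon$.

### 3.2 Random weights for the realizable regime

When the risk is small, random weights reduce the overhead from polynomial to polylogarithmic in $1/\varepsilon$. In this subsection $W,W_1,W_2,\ldots$ have the Pareto density
$$\nu(w)=3w^{-4},\qquad w\ge1,$$
with mean $3/2$ and variance $3/4$. Fix $\varepsilon\in(0,1)$ and set $K=\min\{t,\lceil\log(1/\varepsilon)\rceil\}$.

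**Theorem 3.** *Let $m\ge512\,tK^3$ and $P\in\mathcal P$.*

*(a) If $\mathcal A$ has accuracy $\varepsilon$, then $\mathbb E\,R_P(\hat h_m)\le C\,(R_P(\mathcal F)+\varepsilon)$. In particular, $\hat h_m$ has accuracy $C\varepsilon$ in a realizable problem.*

*(b) Suppose instead that $\mathbb P\{R_Q(\mathcal A(Q))>\varepsilon\}\le\delta$ for all $Q\in\mathcal P$, and that also $m\ge1/\varepsilon$. Then $\mathbb P\{R_P(\hat h_m)>\lambda\varepsilon\}\le\delta+C/\lambda$ for every $\lambda>0$.*

The proof rests on the following lemma. It says that adding one randomly weighted point cannot make an event much less likely, unless that event was already rare.

**Lemma 4.** *There is an absolute constant $C_0$ with the following property. Let $|v|\ge512\,tK^3$, $z\in\mathcal Z$ and $0\preceq M\preceq I$, and put $g(w)=\langle\psi_{v+we_z}^{\otimes t},M\psi_{v+we_z}^{\otimes t}\rangle$. Then*
$$g(0)\le C_0\big(\mathbb E\,g(W)+\varepsilon\big).$$

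The lemma is proved in Appendix A.1. For intuition about the exponent, note that a new point of unit weight has amplitude about $a=\sqrt{t/m}$ in the $t$ copies. For $a\lesssim\sqrt K$, the state is approximately a polynomial of degree $K$ in $a$, up to normalization. On an interval of length $\sqrt K$, such a polynomial can resolve distances of order $\sqrt K/K^2$ from the endpoint, but no smaller ones. This suggests taking $a\approx K^{-3/2}$, that is, $m\approx tK^3$. The heavy tail of $W$ ensures that the whole interval is probed.

*Proof of Theorem 3.* (a) Condition on $Z_1,\ldots,Z_{m+1}$ and $W_1,\ldots,W_m$. Since $|v_m|\ge m$, Lemma 4 applies with $z=Z_{m+1}$ and the operator in (1) for $\phi=\ell(\cdot,Z_{m+1})$. Thus
$$\mathbb E\,R_P(\hat h_m)\le C_0\big(\mathbb E\,\ell(\hat h_{m+1},Z_{m+1})+\varepsilon\big).$$
Write $\ell_i=\ell(\hat h_{m+1},Z_i)$. We use in turn symmetry with $W_i\ge1$, and the accuracy of $\mathcal A$ at $Q_{m+1}$. For every $f\in\mathcal F$,
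$$\mathbb E\,\ell_{m+1}\le\mathbb E\,\frac{\sum_{i\le m+1}W_i\ell_i}{m+1}\le\mathbb E\,\frac{\sum_{i\le m+1}W_i(\ell(f,Z_i)+\varepsilon)}{m+1}=\frac32\,(R_P(f)+\varepsilon).$$

(b) Let $J(h)=\mathbf 1\{\sum_{i\le m}\ell(h,Z_i)\le2\varepsilon m\}$, and now take $\phi=\ell(\cdot,Z_{m+1})J(\cdot)$. Lemma 4 and symmetry give
$$\mathbb E\big[R_P(\hat h_m)J(\hat h_m)\big]\le C_0\Big(\frac1{m+1}\,\mathbb E\sum_{i\le m+1}\ell_i\,\mathbf 1\Big\{\sum_{j\ne i}\ell_j\le2\varepsilon m\Big\}+\varepsilon\Big).$$
If any indicator equals one, then $\sum_i\ell_i\le2\varepsilon m+1$. So the right side is at most $4C_0\varepsilon$.

Next, $J(\hat h_m)=1$ whenever $R_{Q_m}(\hat h_m)\le\varepsilon$ and $|v_m|\le2m$. By Chebyshev's inequality, these conditions fail with probability at most $\delta+3/m\le\delta+3\varepsilon$. Markov's inequality then gives
$$\mathbb P\{R_P(\hat h_m)>\lambda\varepsilon\}\le\delta+3\varepsilon+4C_0/\lambda.$$
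We may assume $\varepsilon<1/\lambda$, since otherwise the left side vanishes. ∎

### 3.3 Computational cost

Preparing the copies one at a time would take about $tm$ operations. Preparing them together is much cheaper, and needs no quantum random access memory.

**Proposition 5.** *Let $t\le m$ and $\eta\in(0,1/2)$. For either choice of weights, there is a uniform circuit of size $mn\operatorname{polylog}(m/\eta)$ that, given $Z_1,\ldots,Z_m$, prepares the mixture of $\psi_{v_m}^{\otimes t}$ over the weights to within trace distance $\eta$.*

Take $\eta=\varepsilon$ in a realizable problem. A learner of size $T$ and accuracy $\varepsilon$ then becomes a learner from classical examples with accuracy $C\varepsilon$ and size
$$T+tn\operatorname{polylog}(t/\varepsilon)\le T\operatorname{polylog}(t/\varepsilon).$$
In this sense, quantum examples cannot provide even a polynomial speedup.

**Corollary 6.** *Consider realizable or agnostic distribution-free PAC learning with efficiently evaluable hypotheses and loss. A class is learnable in polynomial time from quantum examples if and only if it is learnable in quantum polynomial time from classical examples, with the same hypothesis class. This holds relative to every oracle.*

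*Proof.* Running the given learner with error and failure probability both equal to $\varepsilon$ yields accuracy $2\varepsilon$. Theorem 2 and Proposition 5 then give accuracy $4\varepsilon$ from classical examples in polynomial time.

By Markov's inequality, one run has risk at most $R_P(\mathcal F)+5\varepsilon$ with probability at least $\varepsilon/2$. Repeat $O(\varepsilon^{-1}\log(2/\delta))$ times and select the best output on a holdout set. This gives excess risk $O(\varepsilon)$ with probability $1-\delta$. The given learner is used only as a black box, so the argument relativizes. The converse follows by measuring the examples. ∎

## 4 Examples at the boundaries

The first two examples show that the overheads in Section 3 are needed by every method, even with unlimited computation. The third shows that Definition 1 cannot be dropped.

### 4.1 Example: finding an unlikely point

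Let $N$ be even, $\mathcal Z=\mathcal H=\mathcal F=[N]$ and $\ell(h,z)=\mathbf 1\{h=z\}$. Let $\mathcal P$ contain all distributions supported on at most $N/2$ points. The learner must name a point of small probability. This problem is distribution-free and realizable.

**Theorem 7.** *For all sufficiently large $N$:*

*(a) If $\sqrt N\le t\le N$, then $t$ quantum examples suffice for accuracy $C/(t\log^3N)$.*

*(b) No learner with at most $N/4$ classical examples has accuracy below $2/(3N)$.*

To compare with Theorem 3, fix any $\lambda\ge1$ and let $\varepsilon=1/(2\lambda N)$. Then $O(\lambda N/\log^3N)$ quantum examples give accuracy $\varepsilon$, while $N/4$ classical examples do not even give accuracy $\lambda\varepsilon$. The factor $\log^3(1/\varepsilon)$ is therefore necessary, whatever constant loss in accuracy is allowed.

### 4.2 Example: competing with weak predictors

Let $N=2^d$ and $\mathcal Z=\{0,1\}^d\times\{\pm1\}$, and let $\mathcal P$ contain all distributions. A function $h:\{0,1\}^d\to[-1,1]$ represents a randomized classifier, with loss $(1-yh(x))/2$.

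Fix $\kappa\in(0,1]$. Let $\mathcal F$ contain all $h$ with $\|h\|_\infty\le\kappa/\sqrt N$. Let $\mathcal H$ consist of $\mathcal F$ and the signed parities $\pm\chi_s$, where $\chi_s(x)=(-1)^{s\cdot x}$.

**Theorem 8.** *One quantum example suffices for accuracy $\varepsilon=\kappa^2/(8\sqrt N)$. No learner with at most $\kappa^2N/(32\log(2N))$ classical examples has accuracy below $2\varepsilon/\kappa$.*

For each fixed $\kappa$, the ratio of sample sizes has order $\varepsilon^{-2}/\log(1/\varepsilon)$. Hence Theorem 2 is optimal up to one logarithm.

### 4.3 Example: the uniform distribution

For a Boolean function $f$, let $P_f$ be the law of $(X,f(X))$ with $X$ uniform. A *generator* is a polynomial-size circuit, classical or quantum, that outputs a random string.

**Theorem 9.** *Assume that quantum-secure one-way functions exist. Then there is a class of Boolean functions on $2n$ bits, computable by polynomial-size circuits, with the following properties.*

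*(a) From quantum examples of $P_f$, in time $\operatorname{poly}(n,1/\varepsilon,\log(1/\delta))$, one can find with probability $1-\delta$ both a hypothesis of error at most $\varepsilon$ and a generator within total variation distance $\varepsilon$ of $P_f$.*

*(b) No quantum polynomial-time algorithm does either from classical examples with $\varepsilon=\delta=1/10$.*

This gives a separation of the kind found by Chen (2026) without an oracle, and for prediction as well as generation.

## 5 Discussion

The value of quantum examples comes almost entirely from promises about the data distribution. Without such promises, they save at most a polynomial factor in $1/\varepsilon$ in sample size, and only a factor $\log^3(1/\varepsilon)$ in realizable problems. One consequence is that superpolynomial hardness results for distribution-free PAC learning by quantum computers extend automatically from classical to quantum examples.

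### 5.1 Related literature

**Quantum sample complexity.** Servedio and Gortler (2004) related quantum and classical sample sizes polynomially for binary classification, and Arunachalam and de Wolf (2018) reduced the gap to a constant. Mohan and Tewari (2023) treat finite label sets, and Senge (2026, §10.30.63) reports a tight realizable bound for arbitrary label sets. These are lower bounds for particular tasks, and they do not convert one efficient learner into another. Access to a state-preparation circuit is a stronger model, studied by Salmon et al. (2024) and Isogai et al. (2026).

**Resampling and stability.** Applying a distribution-free guarantee to an empirical distribution is a classical device. Pitt and Valiant (1988) use it for computational hardness, Shalev-Shwartz et al. (2010) to construct stable learners, and Müller et al. (2025) to limit inference on the best risk in a class.

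The closest quantum precedent is Arunachalam et al. (2021), who feed a learner a superposition over sampled ciphertexts in a cryptographic hardness proof. Theorem 2 is a short combination of these ideas. Corollary 6 could also be obtained from the same construction and Occam's razor. Our main additions are the random weights and Lemma 4, which give the optimal overhead, together with the matching separations. The passage from Lemma 4 to Theorem 3 follows the reasoning by which differential privacy implies generalization (Dwork et al., 2015).

**Separations.** The problem in Section 4.1 is a distribution-free relative of complement sampling, for which Benedetti et al. (2025) prove a large advantage when the distribution is uniform on its support. Our use of Chebyshev polynomials parallels their role in support size estimation (Wu and Yang, 2019).

The measurement in Section 4.2 uses interference with a reference state to determine the sign of a correlation. Oliveira (2026) uses this idea to obtain advantage of order $N^{-1/2}$ from one uniform quantum example. Our analysis covers all joint distributions.

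The chain of keys in Theorem 9 adapts an idea of Elbaz et al. (2007), who separated learning from random walks and from independent examples. Grilo et al. (2019) showed that the specific problem of learning with errors is easy given quantum samples.

### 5.2 Extensions and open questions

A factor $\log(1/\varepsilon)$ remains between Theorems 2 and 8. Theorem 8 also uses an output class larger than the benchmark class. We do not know whether a polylogarithmic overhead suffices for agnostic learning when $\mathcal H=\mathcal F$. Finally, the problem in Theorem 7 is not binary classification, for which an efficient simulation with constant overhead may exist.

## References

- Anshu, A. and Arunachalam, S. (2024). A survey on the complexity of learning quantum states. arXiv:2305.20069.
- Arunachalam, S., Grilo, A. B. and Sundaram, A. (2021). Quantum hardness of learning shallow classical circuits. arXiv:1903.02840.
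- Arunachalam, S. and de Wolf, R. (2018). Optimal quantum sample complexity of learning algorithms. *JMLR* 19.
- Batcher, K. E. (1968). Sorting networks and their applications. *AFIPS Spring Joint Computer Conference*.
- Beals, R. et al. (2013). Efficient distributed quantum computing. *Proc. R. Soc. A* 469.
- Benedetti, M., Buhrman, H. and Weggemans, J. (2025). Provable and verifiable quantum advantage in sample complexity. arXiv:2502.08721.
- Bshouty, N. H. and Jackson, J. C. (1999). Learning DNF over the uniform distribution using a quantum example oracle. *SIAM J. Comput.* 28.
- Chen, K. (2026). A quantum/classical example oracle separation for making things up. arXiv:2608.11648.
- Dwork, C., Feldman, V., Hardt, M., Pitassi, T., Reingold, O. and Roth, A. (2015). Preserving statistical validity in adaptive data analysis. *STOC*.
- Elbaz, A., Lee, H. K., Servedio, R. A. and Wan, A. (2007). Separating models of learning from correlated and uncorrelated data. *JMLR* 8.
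- Goldreich, O., Goldwasser, S. and Micali, S. (1986). How to construct random functions. *J. ACM* 33.
- Grilo, A. B., Kerenidis, I. and Zijlstra, T. (2019). Learning with errors is easy with quantum samples. arXiv:1702.08255.
- Grover, L. and Rudolph, T. (2002). Creating superpositions that correspond to efficiently integrable probability distributions. arXiv:quant-ph/0208112.
- Håstad, J., Impagliazzo, R., Levin, L. A. and Luby, M. (1999). A pseudorandom generator from any one-way function. *SIAM J. Comput.* 28.
- Isogai, N., Yoshida, S. and Murao, M. (2026). Advantage of sample complexity in quantum PAC learning requires inverse access to state-preparation unitaries. arXiv:2609.38403.
- Mohan, P. and Tewari, A. (2023). Quantum learning theory beyond batch binary classification. arXiv:2302.07409.
- Müller, M. M., Luo, Y. and Barber, R. F. (2025). Are all models wrong? Fundamental limits in distribution-free empirical model falsification. arXiv preprint.
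- Oliveira, I. C. (2026). Unconditional quantum PAC learning advantage in the large error regime. arXiv:2610.23268.
- Pitt, L. and Valiant, L. G. (1988). Computational limitations on learning from examples. *J. ACM* 35.
- Salmon, W., Strelchuk, S. and Gur, T. (2024). Provable advantage in quantum PAC learning. arXiv:2309.10887.
- Senge, S. (2026). LAIF: Autoresearch for the rest of us. arXiv:2612.01141.
- Servedio, R. A. and Gortler, S. J. (2004). Equivalences and separations between quantum and classical learnability. *SIAM J. Comput.* 33.
- Shalev-Shwartz, S., Shamir, O., Srebro, N. and Sridharan, K. (2010). Learnability, stability and uniform convergence. *JMLR* 11.
- Sweke, R., Seifert, J.-P., Hangleiter, D. and Eisert, J. (2021). On the quantum versus classical learnability of discrete distributions. *Quantum* 5.
- Wu, Y. and Yang, P. (2019). Chebyshev polynomials, moment matching, and optimal estimation of the unseen. *Ann. Statist.* 47.
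- Zhandry, M. (2012). How to construct quantum random functions. *FOCS*.

## Appendix A. Proofs for results in Section 3

### A.1 Proof of Lemma 4

Put $S=|v|$, $B=v(z)$ and $\Lambda=64K^4$. Since $K\le t$, we have $\Lambda\le S$. We may assume $g(0)>0$. We may also assume $B<S$, since otherwise $g$ is constant.

**Step 1: the path of states.** As $w$ varies, $\psi_{v+we_z}$ rotates in a fixed real plane. Its angle $\theta(w)\in[0,\pi/2)$ satisfies $\sin^2\theta(w)=(B+w)/(S+w)$. Let $x(w)=\tan(\theta(w)-\theta(0))$. For a fixed unit vector $\psi^\perp\perp\psi_v$,
$$\psi_{v+we_z}=\frac{\psi_v+x(w)\psi^\perp}{\sqrt{1+x(w)^2}}.$$
By (2), $x(w)^2\le w/S$. Differentiation gives
$$x'(w)=\frac{\sqrt{S-B}}{2\sqrt{B+w}}\cdot\frac{1+x(w)^2}{S+w}.$$
For $w\le S$ the second factor lies in $[1/(2S),1/S]$. Therefore, for $0<u\le w\le S$,
$$\tfrac12x'(w)\le x'(u)\le2\sqrt{w/u}\;x'(w).$$
Integrating these bounds yields
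$$\frac{w\,x'(w)}2\le x(w)\le4w\,x'(w),\qquad x(w)-x(u)\ge\frac{w-u}{8w}\,x(w),\qquad x(u)\le2\sqrt{\frac uw}\,x(w).\tag{3}$$
For the last inequality, write $x(u)=(u/w)\int_0^wx'(yu/w)\,dy$.

Set $\alpha=x(1)$, $\beta=x(\Lambda)$ and $s=\sqrt{\alpha/\beta}$. Then
$$s\le\frac1{2K},\qquad t\beta^2\le\frac{t\Lambda}S\le\frac K8.\tag{4}$$

**Step 2: truncation to a polynomial.** Expand $(\psi_v+x\psi^\perp)^{\otimes t}=\sum_{j=0}^tx^ju_j$. The vectors $u_j$ are orthogonal, with $\|u_j\|^2=\binom tj$. Define
$$p(x)=M^{1/2}\sum_{j\le K}x^ju_j,$$
so that $\|p(0)\|^2=g(0)$.

The omitted part of the normalized state has squared norm $\mathbb P\{\mathrm{Binom}(t,x^2/(1+x^2))>K\}$. This is zero if $K=t$. If $K<t$ and $0\le x\le\beta$, then by (4) it is at most
$$\binom tK\beta^{2K}\le(e/8)^K\le e^{-K}\le\varepsilon.$$
Hence, for $1\le w\le\Lambda$,
$$\|p(x(w))\|^2\le2e^{t\,x(w)^2}\,(g(w)+\varepsilon).\tag{5}$$

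**Step 3: extrapolation to zero.** Let
$$X(\zeta)=\frac{\alpha+\beta}2-\frac{\beta-\alpha}4\,(\zeta+\zeta^{-1}),\qquad\zeta_0=\frac{1-s}{1+s}.$$
Then $X(\zeta_0)=0$, and $X$ maps the unit circle onto $[\alpha,\beta]$. The function $\zeta^Kp(X(\zeta))$ is a vector-valued polynomial, so the logarithm of its norm is subharmonic. Its value at $\zeta_0$ is therefore at most its Poisson integral over the circle.

The Poisson kernel is $(1-\zeta_0^2)/|e^{i\vartheta}-\zeta_0|^2=\sqrt{\alpha\beta}/X(e^{i\vartheta})$. Changing variables to $x=X(e^{i\vartheta})$, we obtain
$$\log g(0)\le2K\log(1/\zeta_0)+\int_\alpha^\beta\log\|p(x)\|^2\;\omega(x)\,dx,\qquad\omega(x)=\frac{\sqrt{\alpha\beta}}{\pi x\sqrt{(x-\alpha)(\beta-x)}},$$
where $\omega$ is a probability density. By (4),
$$2K\log(1/\zeta_0)\le6Ks\le3,\qquad t\int x^2\omega(x)\,dx=t\sqrt{\alpha\beta}\;\frac{\alpha+\beta}2\le ts\beta^2\le\frac1{16}.$$
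Let $\mu(w)=\omega(x(w))\,x'(w)$, a probability density on $[1,\Lambda]$. Using (5),
$$\log g(0)\le4+\int_1^\Lambda\log(g(w)+\varepsilon)\,\mu(w)\,dw.\tag{6}$$

**Step 4: passing to the Pareto law.** The density $\mu$ depends on $v$ and $z$, but (3) bounds it uniformly:
$$\mu(w)=\frac{x'}{\pi x}\sqrt{\frac\alpha x\cdot\frac x{x-\alpha}\cdot\frac\beta{\beta-x}}\le8w^{-5/4}\Big(\frac w{w-1}\cdot\frac\Lambda{\Lambda-w}\Big)^{1/2}.$$
Split $\log(g+\varepsilon)$ as $\log\big((g+\varepsilon)\nu/\mu\big)+20\log\big((\mu/\nu)^{1/20}\big)$, and apply Jensen's inequality to each term. This gives
$$\int\log(g+\varepsilon)\,\mu\le\log\big(\mathbb E\,g(W)+\varepsilon\big)+20\log\int_1^\Lambda\mu^{21/20}\nu^{-1/20}.$$
The last integrand is at most
$$C\,w^{-89/80}\Big(\frac w{w-1}\cdot\frac\Lambda{\Lambda-w}\Big)^{21/40}.$$
Since $21/40<1<89/80$, its integrals over $[1,2]$, $[2,\Lambda/2]$ and $[\Lambda/2,\Lambda]$ are bounded independently of $\Lambda\ge64$. Substituting into (6) proves the lemma. ∎

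### A.2 Proof of Proposition 5

We combine the state preparation method of Grover and Rudolph (2002) with batched table lookup by sorting, as in Beals et al. (2013).

**Batched lookup.** Suppose we are given a table of $O(m)$ records of $b$ bits with distinct keys, and $t\le m$ query keys. Sort records and queries together by key, placing records first in ties. Copy each record's value to the matching queries after it by a linear scan, then sort back.

With the networks of Batcher (1968), this is a Boolean circuit of size $mb\operatorname{polylog}m$. Computing, copying and uncomputing gives a reversible circuit of the same order of size. It XORs the $t$ answers into designated registers and leaves no garbage, so it may be applied to queries in superposition.

**Classical preprocessing.** Generate Pareto weights as $W_i=U_i^{-1/3}$ with $U_i$ uniform on $(0,1)$. With probability at least $1-\eta/3$, all $U_i\ge\eta/(3m)$. On that event, $O(\log(m/\eta))$ bits per weight give relative error at most $\eta/(Ct)$, which changes $\psi_{v_m}^{\otimes t}$ by at most $\eta/3$.

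Sort the sample and merge repeated points, obtaining distinct points $y_j$ with normalized weights $q_j$. Place these at the leaves of a binary tree of depth $\lceil\log_2m\rceil$, padded with zero weights. At each node, store the rotation angle that divides its mass between its children.

**Preparation.** Process the tree level by level, for all $t$ copies together. Look up the angle for each current prefix, rotate the next qubit by that angle, and undo the lookup. This produces $t$ copies of $\sum_j\sqrt{q_j}\,e_j$.

One further lookup writes $y_j$ next to $j$. A last lookup, keyed by $y_j$, erases $j$. Performing each rotation to precision $\eta/(Ct\log(2m))$ gives the stated error and size. ∎

## Appendix B. Proofs for results in Section 4

### B.1 Proof of Theorem 7

For (b), let $P$ be uniform on a uniformly random set of $N/2$ points. Suppose the sample contains $k\le N/4$ distinct values. Given the sample, every point belongs to the support with probability at least $(N/2-k)/(N-k)\ge1/3$. So the average risk of any learner is at least $2/(3N)$.

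For (a), set $K=\lfloor(\log N)/16\rfloor$, $L=2\sqrt K$, $\tau=t/8$ and $r_z=\sqrt{\tau P(z)}$.

**Step 1: a polynomial filter.** Let $T_K$ be the Chebyshev polynomial of degree $K$, and define
$$G(a)=\frac L{2K^2}\Big(1-T_K\big(1-\tfrac{2a}L\big)\Big),\qquad F(a)=\frac{G(a)}a=\sum_{j<K}f_ja^j.$$
Since $T_K(1)=1$ and $T_K'(1)=K^2$, the function $F$ is a polynomial with $F(0)=1$.

For $0\le r\le L$ we have $|T_K(1-2r/L)|\le1$. For $r=yL$ with $y\ge1$ we have $|T_K(1-2y)|\le(4y)^K\le e^{2Ky^2}=e^{r^2/2}$. Thus
$$|G(r)|\,e^{-r^2/2}\le2K^{-3/2}\quad\text{for all }r\ge0.\tag{7}$$

On the complex circle $|a|=L$ we have $|T_K(1-2a/L)|\le(3+\sqrt{10})^K$, so $|F(a)|\le7^K$. Cauchy's estimate gives $|f_j|\le7^KL^{-j}$, and hence
$$D:=\sum_{j<K}f_j^2\,j!\le49^K\sum_j4^{-j}\le2N^{1/4}.$$

We also need to tolerate a phase error $\vartheta$. Write $\Delta=|e^{i\vartheta}-1|$. By $|e^{ij\vartheta}-1|\le j\Delta$ and the Cauchy–Schwarz inequality,
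$$|G(re^{i\vartheta})-G(r)|^2e^{-r^2}\le K^2\Delta^2\Big(\sum_{j=1}^Kf_{j-1}^2\,j!\Big)(1-e^{-r^2})\le K^3D\Delta^2r.$$
Together with (7), this gives
$$r^2|F(re^{i\vartheta})|^2e^{-r^2}\le8K^{-3}+4K^3N^{1/4}\Delta^2r.\tag{8}$$

**Step 2: separating the coordinates.** For $a\in\mathbb C$, let
$$c(a)=e^{-|a|^2/2}\sum_{j\ge0}\frac{a^j}{\sqrt{j!}}\,e_j\in\ell^2$$
be the coherent state. The occupation number basis identifies $\bigoplus_{J\ge0}\mathrm{Sym}^J(\mathbb C^{2N})$ isometrically with $(\ell^2)^{\otimes2N}$. By the multinomial theorem, it sends $e^{-\|u\|^2/2}\bigoplus_Ju^{\otimes J}/\sqrt{J!}$ to $\bigotimes_kc(u_k)$.

The learner draws $J\sim\mathrm{Poisson}(2\tau)$, takes $J$ examples, and appends the qubit $(e_0+e_1)/\sqrt2$ to each. If $J>t$ it outputs an arbitrary point. By a Chernoff bound this has probability at most $e^{-t/2}$, so we analyze the procedure without the cutoff and add $e^{-t/2}$ to its risk.

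Averaging over a common phase removes exactly the cross terms between different values of $J$. So the learner's state is the mixture, over a uniform $\varphi\in[0,2\pi)$, of two copies of $\bigotimes_zc(e^{i\varphi}r_z)$. We condition on $\varphi$.

**Step 3: estimating the phase.** On each factor of the first copy, perform the heterodyne measurement $\pi^{-1}c(y)c(y)^*\,d^2y$. The outcomes are $Y_z=e^{i\varphi}r_z+\xi_z$, where the $\xi_z$ are independent centered complex Gaussians with $\mathbb E|\xi_z|^2=1$.

Let $\hat\varphi=\arg\sum_zY_z$ and $\vartheta=\varphi-\hat\varphi$. Then $\Delta\le2|\sum_z\xi_z|/\sum_zr_z$, and also $\Delta\le2$. Therefore
$$\mathbb E\,\Delta^2\le2\,\mathbb E\,\Delta\le\frac{4\sqrt N}{\sum_zr_z}.\tag{9}$$
Applying $e_j\mapsto e^{-ij\hat\varphi}e_j$ to each factor turns the second copy into $\bigotimes_zc(r_ze^{i\vartheta})$.

**Step 4: selecting a point.** On each factor, measure the projector onto the unit vector $D^{-1/2}\sum_jf_j\sqrt{j!}\,e_j$, and mark $z$ if the measurement accepts. Given $\vartheta$, points are marked independently, with probabilities
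$$q_z=|F(r_ze^{i\vartheta})|^2e^{-r_z^2}/D.$$
Output a uniformly random marked point, or an arbitrary point if none is marked.

At least $N/2$ points lie outside the support, and each is marked with probability $1/D$. The number $V$ of such marked points is binomial, so $\mathbb P\{V=0\}\le e^{-N/(2D)}$ and $\mathbb E[1/(1+V)]\le2D/N$. A point $z$ in the support is thus marked and chosen with conditional probability at most $2Dq_z/N$.

Since $P(z)=r_z^2/\tau$, inequalities (8) and (9) bound the risk by
$$\frac2{N\tau}\,\mathbb E\sum_zr_z^2Dq_z+e^{-N/(2D)}+e^{-t/2}\le\frac{128}{tK^3}+\frac{256K^3}{tN^{1/4}}+e^{-N^{3/4}/4}+e^{-t/2}.$$
For large $N$ and $\sqrt N\le t\le N$, this is at most $C/(t\log^3N)$. ∎

### B.2 Proof of Theorem 8

Let $\gamma=\kappa/\sqrt N$, $b(x)=P(x,1)-P(x,-1)$ and $\operatorname{cor}(h)=\sum_xb(x)h(x)$. Then $R_P(h)=(1-\operatorname{cor}(h))/2$, and the largest correlation in $\mathcal F$ is $\gamma\|b\|_1$.

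**The quantum learner.** After a Hadamard transform on the label, the example is $\sum_x\big(a_+(x)e_{x,+}+a_-(x)e_{x,-}\big)$, where
$$a_\pm(x)=\frac{\sqrt{P(x,1)}\pm\sqrt{P(x,-1)}}{\sqrt2}.$$
Note that $a_+\ge0$ and $b=2a_+a_-$.

Define the orthonormal vectors $\rho=N^{-1/2}\sum_xe_{x,+}$ and $\rho_s=N^{-1/2}\sum_x\chi_s(x)e_{x,-}$. For $s\in\{0,1\}^d$ and $\sigma=\pm1$, let
$$\pi_{s,\sigma}=(N^{-1/2}\rho+\sigma\rho_s)/\sqrt2.$$
The operators $\pi_{s,\sigma}\pi_{s,\sigma}^*$ sum to $\rho\rho^*+\sum_s\rho_s\rho_s^*\preceq I$, so one extra outcome completes them to a measurement. Output $\sigma\chi_s$ on outcome $(s,\sigma)$, and the zero function on the extra outcome.

Write $\hat a(s)=N^{-1/2}\sum_x\chi_s(x)a(x)$ for the Fourier transform. Outcome $(s,\sigma)$ has probability $\frac12\big(N^{-1}\sum a_++\sigma\hat a_-(s)\big)^2$ and yields correlation $\sigma\sqrt N\,\hat b(s)$. By Parseval's identity and the Cauchy–Schwarz inequality,
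$$\mathbb E\operatorname{cor}(\hat h)=\frac4{\sqrt N}\Big(\sum a_+\Big)\Big(\sum a_+a_-^2\Big)\ge\frac4{\sqrt N}\Big(\sum a_+|a_-|\Big)^2=\frac{\|b\|_1^2}{\sqrt N}.$$
The expected excess risk is therefore at most
$$\tfrac12\big(\gamma\|b\|_1-\|b\|_1^2/\sqrt N\big)\le\gamma^2\sqrt N/8=\varepsilon.$$

**Classical learners.** Let $X$ be uniform and $Y=f(X)$ for a uniformly random sign function $f$, so that $\|b\|_1=1$. Unobserved labels contribute zero to the expected correlation.

Given the set $U$ of at most $m$ observed inputs, their labels are independent uniform signs. The maximal inequality for $2N$ sub-Gaussian variables gives
$$\mathbb E\operatorname{cor}(\hat h)\le\frac1N\,\mathbb E\sup_{h\in\mathcal H}\sum_{x\in U}f(x)h(x)\le\frac{\gamma m+\sqrt{2m\log(2N)}}N\le\frac\gamma2.$$
So for some $f$ the expected excess risk is at least $\gamma/4=2\varepsilon/\kappa$. ∎

### B.3 Proof of Theorem 9

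The assumption yields an efficiently computable $F:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ with the following property. For a uniform key $k$, no quantum polynomial-time algorithm with query access distinguishes $F(k,\cdot)$ from a random function with non-negligible advantage (Håstad et al., 1999; Goldreich et al., 1986; Zhandry, 2012). We need this only for classical queries.

Write an input as $(u,y,b)\in\{0,1\}^{n-1}\times\{0,1\}^n\times\{0,1\}$. Its *level* $i$ is the position of the first one in $u$, or $n$ if there is none. Let $j(y)=1+(y\bmod n)$. For keys $k_1,\ldots,k_n$, and with $k_0=0^n$, define
$$f(u,y,b)=F(k_i,y)\oplus\big(b\cdot k_{i-1}[j(y)]\big).$$

**(a)** Measure $u$ and $y$ in a quantum example. Then apply Hadamard gates to $b$ and to the label, and measure both. With probability $1/2$ the label reads one, and in that case the other bit equals $k_{i-1}[j(y)]$. Each pair $(i,j)$ occurs with probability at least $2^{-i}/(2n)$.

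Let $r=\lceil\log_2(1/\varepsilon)\rceil$. If $r<n$, then $O(n2^r\log(n/\delta))$ examples reveal $k_1,\ldots,k_r$ with probability $1-\delta$. These keys determine $f$ outside a set of measure $2^{-r}\le\varepsilon$. If $r\ge n$, the domain has $O(\varepsilon^{-2})$ points and the entire truth table can be collected. In both cases, a hypothesis $h$ of error at most $\varepsilon$ gives the required generator $(X,h(X))$.

**(b)** Since a hypothesis gives a generator, it suffices to consider generation. Choose the keys independently and uniformly. Run the algorithm on $m=\operatorname{poly}(n)$ classical examples, and draw one string $(u,y,b,c)$ from its generator.

Define a score as follows. It is $0$ if the level is not $1$ or if $y$ appeared in the training sample. Otherwise it is $+1$ if $c=F(k_1,y)$, and $-1$ if not. A fresh draw from $P_f$ would have expected score at least $1/2-m2^{-n}$. An algorithm that succeeds with $\varepsilon=\delta=1/10$ has expected total variation distance at most $1/5$. Its expected score is therefore at least $1/10-m2^{-n}$.

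For $0\le i\le n$, let $H_i$ be this experiment with $F(k_l,\cdot)$ replaced by an independent random function for every $l>i$, including in the score. Then $H_n$ is the real experiment, and the expected score in $H_0$ is zero.

Compare $H_i$ with $H_{i-1}$. Except with probability $m^2 2^{-n}$, the training values of $y$ are distinct. On this event, the training labels at level $i+1$, if there are any, are uniform bits independent of the keys and the other labels. This holds in both experiments, so these labels can be sampled without $k_i$.

The key $k_i$ then enters only through classical queries to $F(k_i,\cdot)$. Answering those queries with a random function changes $H_i$ into $H_{i-1}$. Choosing $i\in[n]$ uniformly and accepting with probability $(1+\text{score})/2$ thus gives a distinguisher with advantage $\Omega(1/n)$. This contradicts the security of $F$. ∎
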